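\documentclass[11pt,reqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\ma}{\mathbf{a}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
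\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{Step #1:} }

\begin{document}
\title{Non-Rigid Periodic Vortex Motion for the Gross-Pitaevskii Equation in the Disc}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct time periodic solutions of the Gross-Pitaevskii equation in the disc whose vortices follow, for all time, any prescribed nondegenerate periodic orbit of the point vortex system. The orbit need not be a rigid rotation and the Dirichlet data need not be symmetric. Orbits that are periodic in a rotating frame are also covered. The solutions have exactly the period of the orbit, and their zeros stay within $C\e^2|\log\e|^C$ of it. They exist for all small $\e$ outside a set whose measure in $(0,\delta)$ is $O(\delta^K)$, with $K$ as large as we please.
\end{abstract}

\section{Introduction}
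This paper concerns the Gross-Pitaevskii (GP) equation in the unit disc,
\begin{equation}\label{GP}
iu_t=\Delta u+\frac{u(1-|u|^2)}{\e^2}\quad\text{in }\bD\times\bR,\qquad u=g\quad\text{on }\partial\bD\times\bR .
\end{equation}
Here $\e>0$ is small and $g:\partial\bD\to\mathbb S^1$ is a smooth map of degree $n$, the model case being $g_n=e^{in\theta}$. The equation reads $F(u):=iu_t+E'(u)=0$, where $E(u)=\int\frac12|\nabla u|^2+\frac1{4\e^2}(1-|u|^2)^2$ is the Ginzburg-Landau energy.

As $\e\to0$, vortices of degree $\pm1$ move by the point vortex flow, the Hamiltonian flow of the renormalized energy of \cite{BBH}. This was proved on bounded time intervals in \cite{CJ,LX}, and on intervals of length of order $|\log\e|$ in \cite{JS}. In the plane, del Pino, Juneman and Musso \cite{DJM} constructed solutions whose zeros are within $O(\e^2|\log\e|^2)$ of the point vortices on any fixed time interval.

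It is natural to ask whether a \emph{periodic} point vortex orbit is followed for all time by a periodic solution of GP. To our knowledge this has been answered only for relative equilibria, that is, rigidly rotating configurations. Gelantalis and Sternberg \cite{GS} treated the sphere and Chen \cite{Chen} surfaces of revolution. Venkatraman \cite{V} treated symmetric relative equilibria in the disc with $g=g_n$. In these works a rotational ansatz turns GP into an elliptic equation. A general periodic orbit admits no such reduction. Its harmonics come close to resonance with the sound waves of the disc, and there is a small divisor problem. For the Euler equations, non-rigid periodic vortex motion has been obtained by KAM methods in \cite{HHM,HHR}.

Here we answer the question for GP without rigidity or symmetry. Put $\sR_\phi u(x)=e^{in\phi}u(e^{-i\phi}x)$. We consider point vortex orbits $\ma=(\ma_1,\dots,\ma_N)$, with degrees $d_j=\pm1$ and $\sum d_j=n$, such that
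\begin{equation}\label{per}
\ma(t+T)=e^{i\alpha}\ma(t),\qquad\text{where }T>0\text{ and }\sR_\alpha g=g .
\end{equation}
Periodic orbits correspond to $\alpha=0$, and for $g=g_n$ every $\alpha$ is allowed. We call $\ma$ \emph{nondegenerate} if the only solutions of the linearized flow obeying \eqref{per} are those produced by the continuous symmetries (Assumption N in Section \ref{sec:pvf}).

\begin{theorem}\label{main}
Let $\ma$ be a nondegenerate point vortex orbit satisfying \eqref{per}, and let $K\ge1$. There are constants $C,\e_0>0$ and a set $\mathscr E\subset(0,\e_0)$ with
\[
|(0,\delta)\setminus\mathscr E|\le C\delta^K\qquad(0<\delta<\e_0)
\]
such that, for every $\e\in\mathscr E$, problem \eqref{GP} has a solution $u_\e\in C^\infty(\overline\bD\times\bR)$ with $u_\e(\cdot,t+T)=\sR_\alpha u_\e(\cdot,t)$. At each time $u_\e$ has exactly $N$ zeros $x_j^\e(t)$. They have degrees $d_j$, and
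\[
\sup_{t\in\bR}|x_j^\e(t)-\ma_j(t)|\le C\e^2|\log\e|^C .
\]
Moreover $\det\nabla u_\e(\cdot,t)\to\pi\sum_jd_j\delta_{\ma_j(t)}$ in $W^{-1,1}(\bD)$, uniformly in $t$, as $\e\to0$ in $\mathscr E$.
\end{theorem}

When $\ma$ has further symmetries, nondegeneracy is needed only within its symmetry class.

\begin{theorem}\label{sym}
Let $G$ be a group of symmetries of $\ma$, as in Section \ref{sec:pvf}, for which Assumption N holds. Then the conclusion of Theorem \ref{main} holds with a $G$-invariant $u_\e$. If $g=g_n$, $\ma(t)=e^{i\alpha t/T}\ma(0)$ and $G$ contains this rigid motion, then one can take $\mathscr E=(0,\e_0)$.
\end{theorem}

The last sentence recovers the theorem of \cite{V} under its Assumption A, with a rate and without requiring $k$-fold symmetry. Theorem \ref{main} reaches well beyond relative equilibria. For $g=g_2$, for instance, it applies to an open set of initial configurations (Proposition \ref{examples}).

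Three limitations remain. We do not treat degenerate orbits. We do not know whether, for non-rigid orbits, the exceptional values of $\e$ can be avoided by adjusting the period. Finally, the control of high frequencies uses the geometry of the disc.

The proof has three parts. In Section \ref{sec:app} we build a manifold of vortex states that is invariant up to any power of $\e$, and an approximate periodic solution on it. In Section \ref{sec:mon} we show that the small eigenvalues of the space-time linearized operator increase with $|\log\e|$. This is the heart of the matter, since vortex cores scatter sound waves of wavelength $\e$ strongly and cannot be treated perturbatively. We use a dilation identity around each vortex, in the spirit of Mourre \cite{M}, which requires no information on embedded eigenvalues of the planar vortex. In Section \ref{sec:it} we run a Newton scheme. Its two principles, variation of eigenvalues and separation of singular sites, come from Craig and Wayne \cite{CW}, Bourgain \cite{Bo} and Berti and Bolle \cite{BB}. The separation is deduced here from the recurrence relation for Bessel functions. Appendix \ref{app} contains this argument and a coercivity lemma based on \cite{DFK,CP}.

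\medskip\noindent\textbf{Notation:} We write $(z,w)=\Re z\bar w$, and $\la\cdot,\cdot\ra$, $\|\cdot\|$ for the real $L^2$ product and norm. For functions of time, products, squared norms and quadratic forms are also integrated over $(0,T)$. We use $s=|\log\e|$ as the parameter. Constants $C$ and the symbol $O(\cdot)$ are uniform in $\e$, whereas $A\lesssim B$ and $A=O_*(B)$ mean $|A|\le Cs^CB$. A quantity is \emph{negligible}, and is denoted $\varkappa$, if it is $O(s^{-k})$ for every $k$. Examples are $\e^{1/4}$ and $e^{-\sqrt s}$. Throughout, $\e$ is small.

\section{Renormalized Energy and the Point Vortex Flow}\label{sec:pvf}
Let $a=(a_1,\dots,a_N)$ be distinct points of $\bD$ and put $z_j=x-a_j$. The canonical harmonic map $u^*=e^{i\Theta}$ equals $\prod_j(z_j/|z_j|)^{d_j}$ times the harmonic phase factor for which $u^*=g$ on $\partial\bD$. Near $a_j$ we write $u^*=e^{iH_j}(z_j/|z_j|)^{d_j}$, with $H_j$ harmonic. By \cite[Theorem VIII.3]{BBH}, the renormalized energy satisfies $\nabla_{a_j}W=2\pi d_j\nabla H_j(a_j)^\perp$. The point vortex flow is
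\begin{equation}\label{pvf}
\dot a=v_0(a),\qquad v_{0,j}(a)=-2\nabla H_j(a_j).
\end{equation}
Equivalently $\Omega\dot a=-\nabla W(a)$, where $(\Omega y)_j=\pi d_jy_j^\perp$.

A pair $(\tau,\phi)$ with $\sR_\phi g=g$ acts on functions by $u\mapsto\sR_\phi u(\cdot,t-\tau)$ and on paths by $y\mapsto e^{i\phi}y(t-\tau)$. A \emph{group of symmetries} of $\ma$ is a group $G$ of such pairs which contains $(T,\alpha)$ and maps $\ma$ to itself, up to relabeling vortices of equal degree. We include that relabeling in the action on paths. In Theorem \ref{main}, $G$ is generated by $(T,\alpha)$. From now on all time dependent paths and functions on $\bD$ are $G$-invariant.

\medskip\noindent\textbf{Assumption N:} \emph{Every $G$-invariant solution of $\dot y=Dv_0(\ma)y$ is a linear combination of $\dot\ma$ and, if $g$ is invariant under all $\sR_\phi$, of $i\ma$.}

\medskip
Choose a basis $\{y_q\}$ of these solutions from among $\dot\ma$ and $i\ma$. Let $\Gamma_q$ be the corresponding generators $\partial_t$ or $in-\partial_\theta$ acting on functions. Invariance of $E$ and integration by parts give
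\begin{equation}\label{noether}
\la F(u),\Gamma_qu\ra=0\qquad\text{for every smooth $u$ with boundary values }g .
\end{equation}

\begin{proposition}\label{examples}
Theorem \ref{main} applies to the following orbits.
\begin{enumerate}
\item[(i)] For $N=n=1$ and any $g$: all level curves of $W$ near $\partial\bD$, except for a discrete set.
\item[(ii)] For $g=g_2$ and $d=(1,1)$: every orbit for which the initial midpoint lies in a given compact subset of $\bD\setminus\{0\}$ and the initial separation is small enough. None of these is a relative equilibrium.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Here $W$ is $-\pi\log(1-|a|^2)$ plus a harmonic function that is smooth up to the boundary. The high level sets are closed orbits. Their period is analytic in the energy and tends to $0$, so its derivative vanishes only on a discrete set. Off that set Assumption N holds.

(ii) In this case $e^{-W/\pi}=|a_1-a_2|^2(1-|a_1|^2)(1-|a_2|^2)|1-\bar a_1a_2|^2$, see \cite[Section 2]{V}. Write $a_{1,2}=c\pm z$. Rotations are generated by the conserved quantity $I=|c|^2+|z|^2$. Reducing by them, we take $c>0$ and are left with one degree of freedom $z$, and $e^{-W/\pi}=4|z|^2((1-I)^4+O(|z|))$. The reduced orbits near $z=0$ are closed curves, which gives \eqref{per}. If $\pi J$ is the enclosed area, then $(I,J)$ are action variables up to a constant factor, and
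\[
W=-\pi\log(4J)-4\pi\log(1-I)+J\,\widetilde W(I,J)
\]
with $\widetilde W$ smooth. The Hessian in $(I,J)$ is invertible for small $J$. In action-angle coordinates, a linearized solution obeying \eqref{per} therefore varies only the two angles. This is Assumption N.
\end{proof}

\section{Approximate Periodic Solutions via a Slow Manifold}\label{sec:app}
Fix $r_0>0$ so that $\ma$ stays in the set of configurations whose points are more than $4r_0$ from each other and from $\partial\bD$. In this section $a$ is a free parameter in that set, and $\partial_l$, $1\le l\le 2N$, are the derivatives in its real coordinates. We seek $U(a,s)$ and $v(a,s)$ for which
\[
\cR(U,v):=iD_aU\,v+E'(U)
\]
is very small. We have $E''(U)=-\Delta+P_U$, where $P_Uh=\e^{-2}\big(2(U,h)U-(1-|U|^2)h\big)$.

\subsection{The First Approximation}
Let $V_j(z)=f(|z|/\e)(z/|z|)^{d_j}$ be the planar vortex. Its profile satisfies $(\varrho\partial_\varrho)^k(1-f)=O(\varrho^{-2})$ at infinity, see \cite{HH}. Let $\zeta$ be a radial cutoff, equal to $1$ on $B_1$ and supported in $B_2$. Set
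\[
r=\e+\min_j|z_j|,\qquad \sd=\tfrac12(1-|x|^2),\qquad b=|\nabla\Theta|^2-D_a\Theta\,v_0 .
\]
For real $\rho$,
\begin{equation}\label{madelung}
\overline{u^*}\,\cR(\rho u^*,v_0)=-\Delta\rho+\rho\big(b-\e^{-2}(1-\rho^2)\big)+i\big(D_a\rho\,v_0-2\nabla\Theta\cdot\nabla\rho\big).
\end{equation}
We define $U_1=\rho u^*$, where
\begin{gather*}
\rho_0=1-\sum_j\zeta(z_j/r_0)\big(1-f(|z_j|/\e)\big),\qquad b_0=b-\e^{-2}(1-\rho_0^2)-\Delta\rho_0/\rho_0,\\
\rho=\rho_0-\tfrac12\e^2b_0\,\eta\,\big(1-e^{-\sqrt2\,\sd/\e}\big),\qquad \eta=\prod_j\big(1-\zeta(z_j/\e)\big).
\end{gather*}
Then $U_1$ is smooth and equals $g$ on $\partial\bD$.

We need derivatives that move with the vortices. If $\partial_l$ moves $a_j$ in the direction $e$, put $\xi_l=\zeta(z_j/r_0)e$ and $\gamma_l=(\partial_l+\xi_l\cdot\nabla)\Theta$, which is smooth. Let
\[
\cD_0=\partial_s,\qquad \cD_l=\partial_l+\xi_l\cdot\nabla-i\gamma_l ,
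\]
and let $\cD^k$ denote any product of $k$ of these operators. Since $\cD_l(\phi u^*)=u^*(\partial_l+\xi_l\cdot\nabla)\phi$, near $a_j$ they differentiate the amplitude $\phi$ at fixed $z_j$. On amplitudes such as $\rho$, $\cD_l$ stands for $\partial_l+\xi_l\cdot\nabla$.

\begin{lemma}\label{first}
Let $\cR_1=\cR(U_1,v_0)$ and $\mathsf q=b-\e^{-2}(1-\rho^2)$. Then
\begin{gather}
1-\rho=O(\e^2r^{-2}),\qquad \partial_l\rho=O(\e^2r^{-3}),\qquad \partial_lU_1=O(r^{-1}),\label{basic}\\
\cR_1=O(\e^2r^{-2}+\e e^{-\sd/\e}),\qquad \mathsf q=O(\e^2r^{-4}+e^{-\sd/\e})\ \text{ for }r\ge2\e,\label{R1}\\
\la\cR_1,\partial_lU_1\ra=O_*(\e^2).\label{parity}
\end{gather}
These bounds persist when $\cD^k$ is applied, or $\partial^k_{a,s}$ in the case of \eqref{parity}.
\end{lemma}
\begin{proof}
Near $a_j$ write $z=z_j$ and $\theta_j=\arg z$. By \eqref{pvf} and the equation for $f$,
\[
b_0=b-|z|^{-2}=2d_j\nabla\theta_j\cdot\big(\nabla H_j-\nabla H_j(a_j)\big)+|\nabla H_j|^2-D_aH_j\,v_0 .
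\]
Hence $\nabla^kb_0=O(|z|^{-k})$, and \eqref{basic} follows. There the imaginary part of \eqref{madelung} equals the derivative of $\rho$ along $v_0$ at fixed $z$, minus $2(d_j\nabla\theta_j+\nabla H_j-\nabla H_j(a_j))\cdot\nabla\rho$. As $\rho_0$ is radial, this is $O(\e^2r^{-2})$. Elsewhere it is $O(\e^2+\e e^{-\sd/\e})$.

With $\rho'=\rho-\rho_0$, the real part is $\rho_0b_0+(-\Delta+2\e^{-2})\rho'+O(\e^2r^{-2})$. Since $|\nabla\sd|^2=1-2\sd$,
\[
(-\Delta+2\e^{-2})\rho'=-b_0\eta+O(\e^2r^{-2}+\e e^{-\sd/\e}).
\]
This bounds $\cR_1$, and then \eqref{madelung} bounds $\mathsf q$.

For \eqref{parity} we use parity in $z$. The odd part of $b_0$ is $O(|z|)$, and the even part of $\nabla H_j-\nabla H_j(a_j)$ is $O(|z|^2)$. The same computation therefore shows that the odd part of $\overline{u^*}\cR_1$ is $O(\e^2/r)$. The even part of $\overline{u^*}\partial_lU_1$ is $O(1)$. So the product integrates to $O(\int\e^2r^{-2})$. All these expressions keep their form under $\cD^k$.
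\end{proof}

\subsection{The Linear Theory at Fixed Time}
We use the norms
\[
\|h\|_Y^2=\|h/r\|^2+\e^{-2}\|(U_1,h)\|^2,\qquad \|h\|_X^2=\|\nabla h\|^2+\|h\|_Y^2\quad(h\in H^1_0(\bD)).
\]
Replacing $U_1$ by $u^*$ gives equivalent norms. A family $w(a,s)$ is $O_X(\delta)$ if $\|\cD^kw\|_X\lesssim\delta$ for every $k$, and $O_{X^*}(\delta)$ is defined likewise. Lemma \ref{first}, the formula $\overline{u^*}\partial_lU_1=\partial_l\rho+i\rho\partial_l\Theta$, the identity $\int ff'=\frac12$ and Hardy's inequality $\|h/\sd\|\le C\|\nabla h\|$ give
\begin{equation}\label{modes}
\begin{gathered}
\cR_1=O_{X^*}(\e^2),\qquad \partial_lU_1=O_X(\e^{-1}),\qquad i\partial_lU_1=O_{X^*}(\e),\\
\la iD_aU_1y,D_aU_1y'\ra=\Omega y\cdot y'+O(\e)|y||y'| .
\end{gathered}
\end{equation}

Let $\nabla^\rho=\nabla-i\rho^2\nabla\Theta$. For any smooth vector field $\xi$,
\begin{equation}\label{transport}
|\la ih,h'\ra|+|\la i\xi\cdot\nabla^\rho h,h'\ra|\le C\e\|h\|_X\|h'\|_X .
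\end{equation}
To see this, write $h=u^*(\psi_1+i\psi_2)$ and similarly for $h'$. Then $(ih,h')=\psi_1\psi_2'-\psi_2\psi_1'$ and $\|\psi_1\|\le C\e\|h\|_Y$, which bounds the first term. In the second, the part cut off by $1-\eta$ is controlled by $\|(1-\eta)h'\|\le C\e\|h'/r\|$. The rest is $\int\eta\,\xi\cdot(\psi_2'\nabla\psi_1-\psi_1'\nabla\psi_2)$ up to a potential $O(\e^2r^{-3})$, and we integrate by parts in its first term.

Now $\partial_l-i\rho^2\partial_l\Theta=\cD_l-\xi_l\cdot\nabla^\rho+i(1-\rho^2)\gamma_l$. Also $[\cD,\xi\cdot\nabla^\rho]$ has the form $\xi'\cdot\nabla^\rho+O(\e^2r^{-3})$. Thus, with $\sigma=\rho^2D_a\Theta\,v_0$,
\begin{equation}\label{gain}
w=O_X(\delta)\quad\Longrightarrow\quad iD_aw\,v_0+\sigma w=O_{X^*}(\e\delta),\qquad i\partial_lw=O_{X^*}(\delta).
\end{equation}
The operator to invert is therefore
\[
\cQ=-\Delta+P_{U_1}-\sigma .
\]
A related corrected Hessian appears in \cite{DJM}. The operator $\cQ$ and its iterated commutators with $\cD$ are bounded from $X$ to $X^*$.

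We compare $\cQ$ with model operators through a very slowly varying partition $\sum_{j=0}^N\chi_j^2=1$. For $j\ge1$, let $\chi_j$ be a fixed smooth function of $\log\log(1/|z_j|)/\log s$, equal to $1$ for $|z_j|\le e^{-s^{3/4}}$ and to $0$ for $|z_j|\ge e^{-\sqrt s}$. Choose it so that $\chi_0$ is smooth. Let $\bD_0=\{\min_j|z_j|\ge e^{-s^{3/4}}\}$ and $\hat r=r\log(8/r)$. Then
\begin{equation}\label{cut}
\hat r|\nabla\chi_j|+\hat r^2|\Delta\chi_j|\le\frac C{\log s},\qquad r\ge\e^{1/4}\text{ on }\bD_0,\qquad r\le\varkappa\text{ on }\supp\chi_j\ (j\ge1).
\end{equation}
Define
\[
\begin{aligned}
S_0h&=\chi_0\overline{u^*}h,& Q_0&=-\Delta+2\e^{-2}\Re&&\text{on }H^1_0(\bD),\\
S_jh(z)&=(\chi_je^{-iH_j}h)(a_j+z),& Q_j&=-\Delta+P_{V_j}&&\text{on }\bR^2\quad(j\ge1).
\end{aligned}
\]
We use the same letters for operators and their quadratic forms. Finally put
\[
\cN(h)=\sum_{j=0}^NQ_j(S_jh),\qquad c_l[h]=\la h,i\partial_lU_1\ra,\qquad \cG(h)=\int_{\bD_0}|\nabla\psi|^2+\frac{|\psi|^2}{\hat r^2}\quad(\psi=\overline{u^*}h).
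\]
The following lemma is proved in Appendix \ref{app}. It matters that the constant in \eqref{cob} contains no power of $s$.

\begin{lemma}\label{coercive}
Each $Q_j$ is nonnegative on compactly supported functions. For $h\in H^1_0(\bD)$,
\begin{gather}
\|h\|_X^2\lesssim\cN(h)+\e^{-2}|c[h]|^2,\label{coa}\\
\cG(h)\le C\cN(h)+\varkappa\|h\|_X^2,\label{cob}\\
|\cQ(h)-\cN(h)|\le o(1)\cN(h)+\varkappa\|h\|_X^2 .\label{coc}
\end{gather}
\end{lemma}

\subsection{The Slow Manifold and Its Periodic Orbit}
\begin{proposition}\label{slow}
For every $M$ there are smooth $U(a,s)$ and $v(a,s)$, equivariant under the symmetries of $g$ and under relabeling, such that $U-U_1=O_X(\e^2)$ and, for all $k,k'$,
\begin{equation}\label{wbounds}
\|\cD^k(U-U_1)\|_\infty+|\partial_{a,s}^k(v-v_0)|\lesssim\e^2,\qquad \|\nabla^{k'}\cD^k(U-U_1)\|_\infty\le C\e^{7/4-k'} .
\end{equation}
Moreover $\cR(U,v)$ and its first derivatives in $(x,a,s)$ are uniformly $O(\e^{M+3})$.
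\end{proposition}
\begin{proof}
\step1 Consider the linear problem
\begin{equation}\label{lin}
\cQ w+iD_aU_1\,\mu=\phi,\qquad c[w]=c,\qquad (w,\mu)\in H^1_0\times\bR^{2N}.
\end{equation}
By Lemma \ref{coercive}, $\|h\|_X^2\lesssim\cQ(h)$ when $c[h]=0$. We reduce to $c=0$ by subtracting a combination of the $\partial_lU_1$, apply Lax-Milgram, and test with $\partial_lU_1$ to bound $\mu$. By \eqref{modes} this gives a unique solution, with
\[
\|w\|_X+\e|\mu|\lesssim\|\phi\|_{X^*}+\e^{-1}|c| .
\]
Now take $c=0$ and $\phi=O_{X^*}(\delta)$. Applying $\cD^k$ to \eqref{lin} gives a problem of the same form, whose data are controlled by lower derivatives through \eqref{modes}. By induction, $w=O_X(\delta)$ and $\partial^k_{a,s}\mu=O_*(\delta/\e)$.

\step2 Suppose that $U-U_1=O_X(\e^2)$, that $v-v_0=O_*(\e^2)$ with all derivatives, and that $\cR(U,v)=O_{X^*}(\e^{p+1})$ for some $p\ge1$. This holds for $(U_1,v_0)$ with $p=1$. Solve \eqref{lin} with $\phi=-\cR(U,v)$ and $c=0$. Then $w=O_X(\e^{p+1})$, $\mu=O_*(\e^p)$, and
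\begin{multline*}
\cR(U+w,v+\mu)=(iD_aw\,v_0+\sigma w)+iD_aw\,(v-v_0+\mu)+iD_a(U-U_1)\mu\\
+\big(E'(U+w)-E'(U)-E''(U_1)w\big).
\end{multline*}
The first three terms are $O_{X^*}(\e^{p+2})$ by \eqref{gain}. So is the last, because $H^1_0\subset L^4$ and
\begin{equation}\label{tri}
\e^{-2}\int|(U_1,h)||h'||h''|\le C\e^{-1}\|h\|_X\|h'\|_X\|h''\|_X .
\end{equation}
To continue the induction we need $\mu=O_*(\e^2)$ also when $p=1$. Differentiating $E'(U_1)=\cR_1-iD_aU_1v_0$ shows that $\cQ\partial_lU_1=O(r^{-2})$ pointwise, and that it is $O_{X^*}(1)$. Testing \eqref{lin} with $\partial_lU_1$ and using \eqref{parity} gives the required bound. We stop after finitely many steps. Equivariance follows from uniqueness in \eqref{lin}.

\step3 Call a family $w$ \emph{tame} if $\|\nabla^{k'}\cD^kw\|_\infty\le C_{k,k'}\e^{-k'-C_k}$ for all $k,k'$. The family $U_1$ is tame. Tameness is preserved by products and derivatives and, by elliptic regularity at scale $\e$, by solving \eqref{lin}. So all corrections and residuals are tame. The Brezis-Gallouet inequality $\|w\|_\infty\le C\|w\|_{H^1}\log^{1/2}(2+\|w\|_{H^2}/\|w\|_{H^1})$ gives the first bound in \eqref{wbounds}. Interpolation with a very high derivative gives the second. In the same way it turns the $X^*$ bound on $\cR$ into the uniform one, once $p$ is large.
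\end{proof}

We write $d_s$ for the total derivative in $s$ of objects that also depend on $s$ through the vortex path.

\begin{proposition}\label{orbit}
There is a path $\ma_\e=\ma+O_*(\e^2)$, the bound holding for all derivatives in $t$ and $s$, with $\dot\ma_\e=v(\ma_\e)+O(\e^{M+2})$. If $u^0=U(\ma_\e(t),s)$, then $F(u^0)$ and its first derivatives in $(x,t,s)$ are $O(\e^M)$. The functions $Z_q=iD_aU(\ma_\e)\,\Omega y_q$ satisfy
\begin{equation}\label{gram}
\la Z_q,\Gamma_{q'}u^0\ra=-\pi^2\int_0^Ty_q\cdot y_{q'}\,dt+o(1).
\end{equation}
\end{proposition}
\begin{proof}
The operator $\Omega(\partial_t-Dv_0(\ma))=\Omega\partial_t+D^2W(\ma)$ is self-adjoint and Fredholm on $G$-invariant paths, and its kernel is spanned by the $y_q$. Hence the $\Omega y_q$ span a complement to the range of $\partial_t-Dv_0(\ma)$. The implicit function theorem gives $\ma_\e$ and constants $\kappa_q$ with
\[
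\dot\ma_\e=v(\ma_\e)+\sum_q\kappa_q\Omega y_q,\qquad\int_0^T(\ma_\e-\ma)\cdot y_q\,dt=0,
\]
and with the stated bounds on $\ma_\e-\ma$. By equivariance, $\Gamma_qu^0$ is $D_aU\,\dot\ma_\e$ or $D_aU\,(i\ma_\e)$. So \eqref{gram} follows from \eqref{modes} and $\|\partial_l(U-U_1)\|\lesssim\e^2$. Finally $F(u^0)=\cR(U,v)+\sum\kappa_qZ_q$. Identity \eqref{noether}, its $s$-derivative and \eqref{gram} give $|\kappa_q|+|d_s\kappa_q|\lesssim\e^{M+3}$.
\end{proof}

\section{Monotonicity of the Linearized Operator}\label{sec:mon}
From now on $M\ge10$, and objects depending on $a$ are evaluated at $a=\ma_\e(t)$. Let $P=P_U$ and $\cL=F'(u^0)=i\partial_t-\Delta+P$, so that $d_s\cL=d_sP$. The functions $h$ below are smooth in $t$ with values in $H^2\cap H^1_0$. We call the situation in the last sentence of Theorem \ref{sym} the \emph{rigid case}.

\begin{proposition}\label{mourre}
If $\|\cL h\|+\|c[h]\|\le\e^{3/2}\|h\|$, then $\la d_sP\,h,h\ra\ge\e\|h\|^2$. In the rigid case the hypothesis forces $h=0$.
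\end{proposition}

\noindent\textbf{Sketch of the proof:} Away from the cores, $d_sP$ is the nonnegative operator $4\e^{-2}\Re$. In the cores it has no sign. However, it agrees there with $2Q_j\ge0$ up to a commutator with the dilation, and commutators vanish on null vectors. The cutoff errors are $o(1)$ times the energy, which is acceptable for time frequencies up to order $\e^{-2}$. Higher frequencies carry little mass in the cores. A Fourier multiplier in time lets us treat both ranges together.

\begin{proof}
\step1 \emph{Bounds on $P$.} Let $P_1=P_{U_1}$. By \eqref{basic} and \eqref{wbounds},
\begin{equation}\label{Pb}
|\partial_lP|\le C\e^{-2}r^{-1},\qquad|\partial_sP|\le C\e^{-2},\qquad\|\partial_lP\|_{Y\to Y^*}+\|\partial_l\partial_sP\|_{Y\to Y^*}\le C\e^{-3/2}.
\end{equation}
For the last bound, the terms coming from $P_1$ have the form $O(r^{-3})|h||h'|$ or $O(\e^{-2}r^{-1})|(U_1,h)||h'|$. Those containing $U-U_1$ have coefficients $O(\e^{-5/4})$. Since $d_s\ma_\e=O_*(\e^2)$, the difference $d_sP-\partial_sP$ is negligible as a form on $Y$. By \eqref{wbounds} and \eqref{tri},
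\begin{equation}\label{Pdiff}
P-P_1\text{ and }\partial_s(P-P_1)\text{ are $O_*(1)$ pointwise and $O_*(\e)$ as forms on }X .
\end{equation}
On $\supp\chi_j$, $j\ge1$, the scaling of $V_j$ gives
\begin{equation}\label{Pin}
e^{-iH_j}Pe^{iH_j}=P_{V_j}+O_*(1),\qquad e^{-iH_j}\partial_sP\,e^{iH_j}=2P_{V_j}+z\cdot\nabla P_{V_j}+O_*(1).
\end{equation}
On $\bD_0$ we use $\e^{-2}(1-\rho^2)=b-\mathsf q$, where $b$ does not depend on $s$. For $h=u^*\psi$ this gives
\begin{equation}\label{Pout}
(\partial_sP_1h,h)=\big(4\e^{-2}+O(r^{-2})\big)(\Re\psi)^2+O(\e^2r^{-4}+e^{-\sd/\e})|\psi|^2 .
\end{equation}

\step2 \emph{Splitting in time frequency.} Let $\lambda=A\e^{-2}$, where $A\ge1$ will be fixed in Step 7. Let $\beta_1>0$ and $\beta_2\ge0$ be fixed smooth even functions of $\xi/\lambda$ with $\beta_1^2+\beta_2^2=1$, such that
\[
\beta_1=1\ \text{ for }|\xi|\le\lambda,\qquad\beta_1=(\lambda/|\xi|)^{1/2}\ \text{ for }|\xi|\ge2\lambda .
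\]
Put $\beta=\beta_2/\beta_1$, so that $1+\beta^2$ is comparable to $1+|\xi|/\lambda$. We regard these functions as Fourier multipliers in $t$, and set
\[
h_1=\beta_1h,\qquad h_2=\beta_2h=\beta h_1,\qquad \cE=\cN(h_1)+\e^{-2}\|h_2\|^2 .
\]
The kernel $\mathsf k$ of any of the three multipliers satisfies $\int|\tau\mathsf k(\tau)|(1+|\tau|/\e)^8d\tau\le C\e^2$. The kernels of $\beta_1$ and $\beta_2-1$ are also integrable against the weight $(1+|\tau|/\e)^8$. The $Y$ norms at times $t$ and $t-\tau$ differ by a factor of at most $C(1+|\tau|/\e)^2$, and the same holds for $\|h/r\|$. So $\beta_1,\beta_2$ are bounded for these norms. The formula
\[
[\beta_i,B]h(t)=\int\mathsf k(\tau)\big(B(t-\tau)-B(t)\big)h(t-\tau)\,d\tau
\]
bounds the commutator of any of the multipliers with an operator $B(t)$ by $C\e^2\sup\|\partial_tB\|$. Using \eqref{Pb}, we find that $\phi:=\cL h_1=\beta_1\cL h+[P,\beta_1]h$ satisfies
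\begin{equation}\label{phib}
\|\phi\|\le C\|h\|_Y,\qquad\|\phi\|_{Y^*}\le C\e^{1/2}\|h\|_Y .
\end{equation}
Similarly $\|c[h_1]\|\lesssim\e^{3/2}\|h\|_Y$, because $\partial_t\partial_lU_1=O(r^{-2})$. From $h=\beta_1h_1+\beta_2h_2$ we get $\|h\|_Y\le C(\|h_1\|_X+\e^{-1}\|h_2\|)$. Lemma \ref{coercive} now yields
\begin{equation}\label{Econtrol}
\|h_1\|_X^2+\|h\|_Y^2\lesssim\cE,\qquad\cG(h_1)\le C\cE .
\end{equation}
The commutator bound also gives
\begin{equation}\label{split}
\la d_sP\,h,h\ra=\la\partial_sP\,h_1,h_1\ra+\la\partial_sP\,h_2,h_2\ra+o(\cE).
\end{equation}
Put $k_j=S_jh_1$. Since $\|\partial_tS_j\|_{H^1\to L^2}\le C\e^{-1/4}$, we have
\begin{equation}\label{Sh2}
\e^{-2}\|S_jh_2-\beta k_j\|^2=o(\cE).
\end{equation}

\step3 \emph{The localized equations.} Define $e_j=(i\partial_t+Q_j)k_j$. The operators $Q_j$ do not depend on time. Translation by $T$ acts on $k_j$ by a rotation that commutes with $Q_j$. Hence the spectral calculus of $\partial_t$ is available and commutes with $Q_j$.

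Let $j\ge1$ and $\tilde h(z)=(e^{-iH_j}h_1)(a_j+z)$. The changes of phase and of frame produce first order terms with bounded coefficients. By \eqref{Pin}, \eqref{phib} and \eqref{Econtrol},
\[
e_j=e_j'+e_j'',\qquad e_j'=-2\nabla\chi_j\cdot\nabla\tilde h-\tilde h\Delta\chi_j,\qquad\|e_j''\|\lesssim\cE^{1/2}.
\]
Both parts are supported in $\supp\chi_j$, and $e_j'$ is supported in $\bD_0$. With $\psi=\overline{u^*}h_1$ we have $\tilde h=(z/|z|)^{d_j}\psi$, and $\nabla\chi_j$ is radial. So \eqref{cut} and \eqref{Econtrol} give
\begin{equation}\label{ein}
\|\hat re_j'\|=o(\cE^{1/2}),\qquad\|re_j''\|\le\varkappa\cE^{1/2},\qquad\|e_j\|\lesssim\e^{-1/4}\cE^{1/2}.
\end{equation}
For $j=0$ we compute
\begin{align*}
e_0={}&-2\nabla\chi_0\cdot\nabla\psi-\psi\Delta\chi_0+i\psi\,\partial_t\chi_0+\chi_0\overline{u^*}\big(\phi-(P-P_1)h_1\big)\\
&+\chi_0\Big(2i\nabla\Theta\cdot\nabla\psi-\big(\mathsf q+O_*(\e^2/r)\big)\psi+2\e^{-2}(1-\rho^2)\Re\psi\Big).
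\end{align*}
Pair this with $k\in H^1_0(\bD)$. Hardy's inequality \eqref{hardy} gives $\|k/\hat r\|^2\le CQ_0(k)$ and $\|\chi_0u^*k\|_X^2\lesssim Q_0(k)$. The first two terms thus contribute $o(\cE^{1/2})Q_0(k)^{1/2}$. The others are negligible by \eqref{R1}, \eqref{cut}, \eqref{Pdiff} and \eqref{phib}. For the term containing $\nabla\Theta$, integrate by parts as in \eqref{transport} and use $|\nabla\Theta|\le C\e^{-1/4}$. Therefore
\begin{equation}\label{eout}
\la Q_0^{-1}e_0,e_0\ra=o(\cE).
\end{equation}

\step4 \emph{The dilation identity.} For $j\ge1$, test the equation for $k_j$ with $\tilde k=z\cdot\nabla k_j+k_j$. The time derivative drops out, since $z\cdot\nabla+1$ is antisymmetric and commutes with $i\partial_t$. Integration by parts gives
\[
\la(2P_{V_j}+z\cdot\nabla P_{V_j})k_j,k_j\ra=2Q_j(k_j)-2\la e_j,\tilde k\ra .
\]
We have $\|\tilde k/\hat r\|_{L^2(\bD_0)}^2\le C\cG(h_1)$ and $\|\tilde k/r\|\le C\|h_1\|_X$. So the last term is $o(\cE)$ by \eqref{ein}. Now write $\la\partial_sPh_i,h_i\ra=\sum_j\la\partial_sP\chi_jh_i,\chi_jh_i\ra$. For $h_1$ we use \eqref{Pdiff}--\eqref{Pout} and $\|k_j\|\le\varkappa\|h_1\|_X$ for $j\ge1$. For $h_2$ we use the pointwise bounds in Step 1 and \eqref{Sh2}. Then \eqref{split} becomes
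\begin{equation}\label{virial}
\la d_sP\,h,h\ra\ge\sum_{j\ge1}\big(2Q_j(k_j)-C\e^{-2}\|\beta k_j\|^2\big)+4\e^{-2}\big(\|\Re k_0\|^2+\|\beta\Re k_0\|^2\big)-o(\cE),
\end{equation}
with $C$ independent of $A$.

\step5 \emph{High frequencies in the cores.} Let $j\ge1$. The operator $\mathfrak b=\beta^2\partial_t^{-1}$ is real, commutes with $Q_j$, and has symbol at most $C\lambda^{-1}\min(1,\beta)$ in modulus. Since $Q_j\ge0$ and $|P_{V_j}|\le C\e^{-2}$,
\[
Q_j(i\mathfrak bk_j)\le Q_j(\mathfrak bk_j)+C\e^{-2}\|\mathfrak bk_j\|^2\le C\lambda^{-2}\big(Q_j(k_j)+\e^{-2}\|\beta k_j\|^2\big).
\]
Testing the equation with $i\mathfrak bk_j$ gives $\|\beta k_j\|^2=\la Q_jk_j-e_j,i\mathfrak bk_j\ra$. The Cauchy-Schwarz inequality for $Q_j$ and \eqref{ein} yield
\begin{equation}\label{high}
\lambda\|\beta k_j\|^2\le CQ_j(k_j)+o(\cE),
\end{equation}
again with $C$ independent of $A$.

\step6 \emph{The outer region.} Expand the real and imaginary parts of $k_0$ in joint eigenfunctions of $-i\partial_t$ and the Dirichlet operator $-\Delta$, with eigenvalues $\xi$ and $\mu$. Call the coefficients $p_1$ and $p_2$. Put $\mu'=\mu+2\e^{-2}$, $x=\sqrt{\mu'}p_1$, $y=\sqrt\mu\,p_2$ and $\vartheta=\xi/\sqrt{\mu\mu'}$. The equation becomes
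\[
x-i\vartheta y=\tilde e_1,\qquad i\vartheta x+y=\tilde e_2,
\]
where $\sum|\tilde e|^2=o(\cE)$ by \eqref{eout}. If $|\vartheta|\notin[\frac12,2]$, then $|x|+|y|\le C|\tilde e|$. Otherwise $\mu\le2|\xi|$ and $|y|\le2|x|+|\tilde e|$. In both cases
\[
|x|^2+|y|^2\le C(|\xi|+\e^{-2})|p_1|^2+C|\tilde e|^2 .
\]
For $|\xi|\ge\lambda$ we also have $|\xi||p_2|^2\le C(|x|^2+|y|^2+|\tilde e|^2)$. This is clear if $\mu\ge|\xi|$. If $\mu<|\xi|$, it follows from the first equation because $\mu'\le3|\xi|$. Summing over all coefficients,
\begin{equation}\label{outer}
Q_0(k_0)+\lambda\|\beta k_0\|^2\le C\lambda\big(\|\Re k_0\|^2+\|\beta\Re k_0\|^2\big)+o(\cE).
\end{equation}

\step7 \emph{Conclusion.} Fix $A$ so large that, by \eqref{high}, the sum in \eqref{virial} is at least $\sum_{j\ge1}Q_j(k_j)-o(\cE)$. By \eqref{Sh2}, $\cE$ is comparable to $\sum_{j\ge0}(Q_j(k_j)+\e^{-2}\|\beta k_j\|^2)$. So \eqref{virial}--\eqref{outer} give $\la d_sP\,h,h\ra\ge C^{-1}\cE$. This is at least $\e\|h\|^2$ by \eqref{Econtrol}.

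In the rigid case put $\varpi=\alpha/T$. Then $h_t=\varpi(in-\partial_\theta)h$ and $\Theta_t=\varpi(n-\partial_\theta\Theta)$, so
\[
h_t-i\sigma h=-\varpi x^\perp\cdot\nabla^\rho h+O_*(\e^2r^{-2})h .
\]
By \eqref{transport} and \eqref{Pdiff}, $\la\cL h,h\ra=\cQ(h)+O_*(\e)\|h\|_X^2$. Lemma \ref{coercive} and the hypothesis give $\|h\|_X^2\lesssim\e\|h\|^2$, whence $h=0$.
\end{proof}

To remove the kernel due to the symmetries we introduce
\[
\cF(w)=F(u^0+w)+\sum_q\la w,Z_q\ra Z_q .
\]

\begin{corollary}\label{cor}
If $\|\cF'(0)h\|\le\e^4\|h\|$, then $\la d_s\cF'(0)h,h\ra\ge\frac\e2\|h\|^2$. In the rigid case the hypothesis forces $h=0$.
\end{corollary}
\begin{proof}
Normalize $\|h\|=1$. The $L^2$ norms of $Z_q$, $d_sZ_q$, $\Gamma_qu^0$ and $\partial_lU$ are $O_*(1)$. Also $\cL\Gamma_qu^0=\Gamma_qF(u^0)=O(\e^M)$. Testing with $\Gamma_qu^0$ and using \eqref{gram} gives $\la h,Z_q\ra=O_*(\e^4)$, and hence $\|\cL h\|\lesssim\e^4$.

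Let $\tilde c_l(t)=\la h(t),i\partial_lU\ra$. Differentiating $\cR(U,v)$ in $a$ gives $\cL\partial_lU=-iD_aU\,\partial_lv+O(\e^M)$. At each time, $\partial_t\tilde c_l=\la h,\cL\partial_lU\ra-\la\cL h,\partial_lU\ra$. Therefore
\[
\|\partial_t\tilde c+Dv(\ma_\e)^{\mathsf T}\tilde c\|\lesssim\e^4,\qquad\int_0^T\tilde c\cdot\Omega y_q\,dt=\la h,Z_q\ra=O_*(\e^4).
\]
By Assumption N, the $\Omega y_q$ span the kernel of $\partial_t+Dv_0(\ma)^{\mathsf T}$. Hence $\|\tilde c\|\lesssim\e^4$. Since $\|c[h]-\tilde c\|\lesssim\e^2$, Proposition \ref{mourre} applies. The finite rank part of $d_s\cF'(0)$ contributes only $O_*(\e^4)$.
\end{proof}

\section{Periodic Solutions to Gross-Pitaevskii via Iteration}\label{sec:it}
Put $\omega=2\pi/T$ and $\varpi=\alpha/T$. The function $\sR_{-\varpi t}u(\cdot,t)$ is $T$-periodic. We expand it in the modes $e^{i(\ell\omega t+m\theta)}$, $\nu=(\ell,m)\in\bZ^2$, and call its components $u_\nu$. The norms
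\[
|u|_k=\sum_\nu(1+|\nu|)^k\|u_\nu\|_{H^2(\bD)}
\]
are algebra norms and dominate $\|u\|_\infty$. By \eqref{wbounds}, each derivative of $U$ costs at most $\e^{-1}$. Thus
\begin{equation}\label{u0}
|u^0|_k+|d_su^0|_k+|Z_q|_k+|d_sZ_q|_k\le C_k\e^{-k-6}.
\end{equation}
On the mode $\nu$, the Dirichlet operator $D=i\partial_t-\Delta$ has the eigenvalues $\mu^2-\xi_\nu$. Here $\xi_\nu=\ell\omega+(n-m)\varpi$, and $\mu$ runs over the positive zeros of the Bessel function $J_m$. These eigenvalues do not depend on $\e$. For $\Lambda\subset\bZ^2$ let $\Pi_\Lambda$ be the projection onto the modes in $\Lambda$. It commutes with $G$.

The next lemma, proved in Appendix \ref{app}, provides a truncation whose edge is far from all small divisors.

\begin{lemma}\label{moat}
Let $R$ be large and $B=R^{1/20}$. There is a set $\Lambda=-\Lambda$ with $\{|\nu|\le4R\}\subset\Lambda\subset\{|\nu|\le8R\}$ such that $D$ has no eigenvalue in $[-B,B]$ on any mode $\nu\in\Lambda$ with $\dist(\nu,\bZ^2\setminus\Lambda)\le B$.
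\end{lemma}

\begin{lemma}\label{leak}
Let $R\ge\e^{-200}$, let $\Pi=\Pi_\Lambda$ with $\Lambda$ as above, and let $|w|_{500}\le1$. If $h=\Pi h$ takes values in $H^2\cap H^1_0$, then
\[
\|(1-\Pi)\cF'(w)h\|\le2R^{-1/40}\|\Pi\cF'(w)h\|+3R^{-6}\|h\| .
\]
\end{lemma}
\begin{proof}
Write $\cF'(w)=D+\cK$. Then $\|\cK\|\le C\e^{-2}\le B^{1/2}$. If $\Sigma,\Sigma'\subset\bZ^2$ are symmetric sets at distance at least $B^{1/2}$, then \eqref{u0} with $k=500$ gives
\[
\|\Pi_\Sigma\cK\Pi_{\Sigma'}\|\le C\e^{-1014}B^{-250}\le R^{-6}.
\]
For the finite rank part of $\cK$, note that one of the two sets avoids $\{|\nu|<\frac12B^{1/2}\}$.

Let $x_i$ be the norm of the part of $h$ on the modes within distance $iB^{1/2}$ of $\bZ^2\setminus\Lambda$. For $i\le B^{1/2}$, Lemma \ref{moat} gives
\[
Bx_i\le\|\Pi\cF'(w)h\|+B^{1/2}x_{i+1}+R^{-6}\|h\| .
\]
Iterating, $B^{1/2}x_1\le2B^{-1/2}\|\Pi\cF'(w)h\|+2R^{-6}\|h\|$. Finally $\|(1-\Pi)\cK h\|\le B^{1/2}x_1+R^{-6}\|h\|$.
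\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{sym}]
We may assume $K\ge200$, and we take $M=521K$. We work on an interval $I=[s_0,s_0+1]$ with $s_0$ large. Let $R_p=8^pe^{K(s_0+1)}$, and let $\Pi_p$ be the projection given by Lemma \ref{moat} with $R=R_p$.

\step1 \emph{The scheme.} Starting from $w_0=0$, we construct functions $w_p$ that are $C^1$ in $s\in I$, vanish on $\partial\bD$, have modes in $\{|\nu|\le R_p\}$, and satisfy
\begin{equation}\label{ind1}
|w_p|_{500}+|d_sw_p|_{500}\le\sum_{i<p}R_i^{-2}.
\end{equation}
Given $w_p$, let $L_p=\Pi_p\cF'(w_p)\Pi_p$. It is self-adjoint with compact resolvent on the $G$-invariant part of the range of $\Pi_p$. With $I_{-1}=I$, define
\[
I_p=\{s\in I_{p-1}:\|L_p^{-1}\|\le R_p^5\},\qquad O_p=\{s\in I:\dist(s,I_p)\le R_p^{-6}\}.
\]
Since $\|d_sL_p\|\le C\e^{-2}$, we have $\|L_p^{-1}\|\le2R_p^5$ on $O_p$. Choose a cutoff $\varphi_p$ supported in $O_p$, equal to $1$ within distance $\frac12R_p^{-6}$ of $I_p$, with $|\varphi_p'|\le CR_p^6$. Set
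\[
h_p=-L_p^{-1}\Pi_p\cF(w_p),\qquad w_{p+1}=w_p+\varphi_ph_p .
\]
Note that $\varphi_p=1$ on $O_{p+1}$.

\step2 \emph{Convergence.} We prove by induction that \eqref{ind1} holds and that
\begin{equation}\label{ind2}
\delta_p:=\sup_{O_p}\big(\|\cF(w_p)\|+R_p^{-7}\|d_s\cF(w_p)\|\big)\le R_p^{-520}.
\end{equation}
For $p=0$ this follows from Proposition \ref{orbit}. Write $R=R_p$. On $O_p$,
\[
\|h_p\|\le2R^5\delta_p,\qquad\|L_pd_sh_p\|\le CR^7\delta_p,\qquad\|d_sh_p\|\le CR^{12}\delta_p .
\]
On the range of $\Pi_p$ we have $\|\Delta h\|\le\|L_ph\|+CR\|h\|$, and there are $O(R^2)$ modes. Hence
\begin{equation}\label{hp}
|h_p|_k\le C_kR^{k+7}\delta_p,\qquad|d_sh_p|_k\le C_kR^{k+14}\delta_p ,
\end{equation}
which gives \eqref{ind1} for $p+1$. On $O_{p+1}$,
\[
\cF(w_{p+1})=(1-\Pi_p)\cF(w_p)+(1-\Pi_p)\cF'(w_p)h_p+\text{(terms of degree 2 and 3 in $h_p$)}.
\]
We estimate the three parts in the norm used in \eqref{ind2}.
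\begin{itemize}
\item If $u^0$ and $Z_q$ are truncated to $|\nu|\le R$, the first part vanishes, because the nonlinearity is cubic. By \eqref{u0} it is therefore at most $C_kR^{-k}$ for every $k$.
\item The second part is at most $CR^{-1/40}\delta_p$. This follows from Lemma \ref{leak}, applied to $h_p$ and to $d_sh_p$, and from $\|d_s\cF'(w_p)h_p\|\le R^6\delta_p$.
\item The third part is at most $R^{15}\delta_p^2$, by \eqref{hp}.
\end{itemize}
Altogether $\delta_{p+1}\le R_p^{-1/50}\delta_p+C_kR_p^{-k}$ for every $k$. Since $R_{p+1}=8R_p$ and $R_0$ is large, this proves \eqref{ind2}. It also shows that $\delta_p=O(R_p^{-k})$ for every $k$. So for $s\in I_\infty=\bigcap I_p$, the $w_p$ converge in every norm $|\cdot|_k$ to a solution of $\cF(w)=0$, with $|w|_{500}\le2R_0^{-2}$.

\step3 \emph{The excluded parameters.} Let $\mu_i(s)$ be the ordered eigenvalues of $L_p$. They are Lipschitz on $I$. For almost every $s$, $\mu_i'=\la d_sL_p\,h,h\ra$ for some unit eigenvector $h$ belonging to $\mu_i$. Suppose $|\mu_i|\le2R_p^{-5}$. Lemma \ref{leak} gives $\|\cF'(w_p)h\|\le CR_p^{-5}$. By \eqref{ind1}, the operator $\cF'(w_p)-\cF'(0)$ and its $s$-derivative have norm at most $\e^5$. Corollary \ref{cor} then gives $\mu_i'\ge\e/4$.

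It follows that $\{s\in I:|\mu_i|\le R_p^{-5}\}$ has measure at most $Ce^{s_0}R_p^{-5}$. By comparison with the eigenvalues of $D$, this set is empty for all but at most $R_p^3$ indices $i$. Hence $|I_{p-1}\setminus I_p|\le R_p^{-1}$, and
\[
|I\setminus I_\infty|\le2e^{-Ks_0}.
\]
Let $\mathscr E$ consist of the numbers $e^{-s}$ with $s\in I_\infty$, as $s_0$ ranges over the large integers. It satisfies the bound in Theorem \ref{main}. In the rigid case, Corollary \ref{cor} shows that $|\mu_i|\le2R_p^{-5}$ never occurs, so $I_\infty=I$.

\step4 \emph{The solution.} Let $s\in I_\infty$ and $u_\e=u^0+w$. This function is smooth in $(t,\theta)$ with values in $H^2$, and $F(u_\e)=-\sum_q\la w,Z_q\ra Z_q$. Elliptic regularity shows that $u_\e\in C^\infty(\overline\bD\times\bR)$ and $\|w\|_{C^1}\le\e^2$. The matrix $\la Z_q,\Gamma_{q'}u_\e\ra$ is invertible by \eqref{gram} and the bound on $|w|_{500}$. So \eqref{noether} forces $\la w,Z_q\ra=0$, and $u_\e$ is a $G$-invariant solution of \eqref{GP}.

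By Proposition \ref{slow}, $u_\e-U_1(\ma_\e(t))$ is $O_*(\e^2)$ in $L^\infty\cap H^1$ and $o(1)$ in $C^1$, uniformly in $t$. We have $|U_1|\ge C^{-1}\min(1,\min_j|z_j|/\e)$. Each zero of $U_1$ is nondegenerate, with derivative of size $\e^{-1}$. Hence $u_\e$ has exactly one zero near each $\ma_{\e,j}(t)$, of degree $d_j$ and at distance $O_*(\e^3)$, and no other zeros. Recall that $\ma_\e-\ma=O_*(\e^2)$. Finally, $\det\nabla u_\e-\det\nabla U_1\to0$ in $L^1$, because $\|\nabla U_1\|\lesssim1$. The explicit formula $\det\nabla U_1=\rho\nabla\rho\times\nabla\Theta$ gives the convergence of the Jacobians.
\end{proof}

\appendix
\section{Some Technical Lemmas}\label{app}
We use Hardy's inequality in the following form. If $\phi$ vanishes for $|z|\ge2$, then for every $r_1\ge0$,
\begin{equation}\label{hardy}
\int_{|z|>r_1}\frac{|\phi|^2}{|z|^2\log^2(8/|z|)}\le4\int_{|z|>r_1}|\nabla\phi|^2 .
\end{equation}
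We also use a result of Chiron and Pacherie \cite[Proposition 1.3]{CP}, which refines \cite{DFK}. Let $V$ be the planar vortex of degree $\pm1$ with $\e=1$, and let $Q=-\Delta+P_V$. There are $C$ and $R>5$ with the following property. Suppose $k'=V\phi\in C_c^\infty(\bR^2\setminus\{0\})$ is orthogonal to $\partial_1V$ and $\partial_2V$ on $B_R$, and $\int_{B_R\setminus B_{R/2}}\operatorname{Im}\phi=0$. Then
\begin{equation}\label{CP}
\int_{|z|<10}\big(|\nabla k'|^2+|k'|^2\big)+\int_{|z|>5}\Big(|\nabla\phi|^2+(\Re\phi)^2+\frac{|\phi|^2}{|z|^2\log^2|z|}\Big)\le CQ(k').
\end{equation}
Now let $k\in H^1(\bR^2)$ have compact support. Choose $y\in\bR^2$ and $\gamma\in\bR$ so that $k'=k-y\cdot\nabla V-i\gamma V$ satisfies the three conditions. Then \eqref{CP} holds with $Q(k)$ on the right. Indeed, the subtracted function $k''$ is bounded and solves $Qk''=0$. For a cutoff $\chi$ equal to $1$ on a large ball, it follows that $Q(k-\chi k'')=Q(k)+\|k''\nabla\chi\|^2$. Logarithmic cutoffs make the last term tend to $0$. We conclude by density and Fatou's lemma. In particular $Q(k)\ge0$.

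\begin{proof}[Proof of Lemma \ref{coercive}]
For $j\ge1$, apply the above after rescaling to write
\[
S_jh=\e y_j\cdot\nabla V_j+i\gamma_jV_j+V_j\phi_j .
\]
Then \eqref{CP} gives $\int_{5\e<|z|<1}|\phi_j|^2|z|^{-2}\lesssim\cN(h)$. Since $S_jh$ vanishes for $r_0<|z|<2r_0$, we get $|\gamma_j|\lesssim\cN(h)^{1/2}+\e|y_j|$. Also $\|\chi_0h\|_X^2\lesssim Q_0(S_0h)$ by \eqref{hardy}. The $X$ norm of the part of $\e\nabla V_j$ in $\bD_0$ is $O(\e^{3/4})$. Summing $h=\sum_j\chi_j(\chi_jh)$, we obtain
\[
\|h+\e D_aU_1\,y\|_X\lesssim\cN(h)^{1/2}+\e^{1/2}|y|,\qquad y=(y_1,\dots,y_N).
\]
Pairing with $i\partial_lU_1$ and using \eqref{modes} gives $|y|\lesssim\cN(h)^{1/2}+\e^{-1}|c[h]|$. This proves \eqref{coa}. It also shows that $|y|+|\gamma_j|\lesssim\|h\|_X$.

On $\bD_0\cap\{|z_j|<r_0\}$ we have $\chi_j\psi=|V_j|(\phi_j+i\gamma_j+\e y_j\cdot\nabla V_j/V_j)$, and $\nabla|V_j|=O(\e^2r^{-3})$. Hence
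\[
\int_{\bD_0}|\nabla(\chi_j\psi)|^2\le C\cN(h)+\varkappa\|h\|_X^2 .
\]
For $j=0$ the same bound is immediate. Apply \eqref{hardy} to each $\chi_j\psi$ and sum, using \eqref{cut}. This gives \eqref{cob}.

For \eqref{coc}, start from $\cQ(h)=\sum_j\cQ(\chi_jh)-\sum_j\|h\nabla\chi_j\|^2$. The last sum is $o(1)\cG(h)$. For $j\ge1$ and $k=S_jh$,
\[
|\cQ(\chi_jh)-Q_j(k)|\le C\int\big(|k||\nabla k|+|k|^2/r\big),
\]
which is negligible by \eqref{cut}. For $k=S_0h=k_1+ik_2$, an integration by parts using $\Delta\Theta=0$ gives
\[
\cQ(\chi_0h)-Q_0(k)=\int4k_1\nabla\Theta\cdot\nabla k_2+\big(\mathsf q+O(\e^2r^{-3})\big)|k|^2-2\e^{-2}(1-\rho^2)k_1^2 .
\]
This is negligible by \eqref{R1}, the bound $r\ge\e^{1/4}$, and Hardy's inequality at $\partial\bD$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{moat}]
Call $(m,\mu)$ a \emph{root} if $m\in\bZ$, $\mu>0$ and $J_m(\mu)=0$. We use standard facts from \cite{Wa}: $\mu>|m|$, zeros of the same $J_m$ are more than $2$ apart, and $J_m$, $J_{m+1}$ have no common positive zero.

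\step1 \emph{Few roots have a close neighbor.} Consider the roots with $\mu^2$ comparable to $R$. We claim that at most $CB^6R^{1/2}$ of them admit a different root $(m+p,\mu')$ with $|p|\le B$ and $|\mu-\mu'|\le CB/\mu$.

Necessarily $p\ne0$. Since $J_{-m}=\pm J_m$, we may assume $p>0$. Put $m=\mu\cos\vartheta$ and $y_i=J_{m+i}(\mu)/J_{m+1}(\mu)$. The Bessel recurrence reads
\[
y_{i+1}+y_{i-1}=2(\cos\vartheta+i/\mu)y_i,\qquad y_0=0,\quad y_1=1 .
\]
With $\mathsf s_i=\sin(i\vartheta)/\sin\vartheta$, so that $|\mathsf s_i|\le i$, it gives $y_i=\mathsf s_i+\frac2\mu\sum_{0<l<i}l\,\mathsf s_{i-l}\,y_l$. As $B^4\ll\mu$, induction yields
\[
|y_i|\le2i,\qquad|y_i-\mathsf s_i|\le CB^4/\mu\qquad(i\le B+1).
\]
The function $J_{m+p}/J_{m+1}(\mu)$ has value $y_p$ and derivative $\frac12(y_{p-1}-y_{p+1})$ at $\mu$. It solves Bessel's equation, whose coefficients are bounded near $\mu$. So its derivative is $O(B)$ on $[\mu-1,\mu+1]$. It vanishes at $\mu'$, and therefore $|y_p|\le CB^2/\mu$.

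We conclude that $|\sin p\vartheta|\le CB^4/\mu$. Thus $|m-\mu\cos(\pi p'/p)|\le CB^4$ for some integers $0\le p'\le p\le B$. For each of the $O(B^2)$ pairs $(p,p')$, every unit interval of $\mu$ contains $O(B^4)$ such roots. This proves the claim.

\step2 \emph{No long chains.} Call $\nu=(\ell,m)$ \emph{resonant} if $|\mu^2-\xi_\nu|\le B$ for some root $(m,\mu)$. Call it \emph{singular} if $\nu$ or $-\nu$ is resonant. A resonant $\nu$ with $3R\le|\nu|\le8R$ has $|m|\le CR^{1/2}$, $\ell>0$, and $\mu^2$ comparable to $R$.

Suppose that a chain of singular sites, with steps of length at most $B$, joins $\{|\nu|\le4R\}$ to $\{|\nu|\ge7R\}$. After a change of sign, it contains a chain of resonant sites in the above annulus along which $\ell$ passes from $5R$ to $6R$. Attach a root to each of these sites. One root serves at most $CB$ consecutive values of $\ell$, so at least $R/(CB)$ different roots occur. Each of them is next to a different root in the chain, and so is counted in Step 1. Hence $R\le CB^7R^{1/2}$, which is false for large $R$.

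\step3 Let $\Sigma$ be the set of singular sites that can be joined by such a chain to a singular site in $\{|\nu|\le4R\}$. By Step 2, $\Sigma\subset\{|\nu|\le7R\}$. Let $\Lambda$ be the union of $\{|\nu|\le4R\}$ and the closed $B$-neighborhood of $\Sigma$. Every singular site of $\Lambda$ lies in $\Sigma$, and is therefore at distance more than $B$ from $\bZ^2\setminus\Lambda$.
\end{proof}

\end{document}
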